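\documentclass[11pt,a4paper]{amsart}

\usepackage{amssymb,amsmath}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pl}{\partial}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\PSL}{\operatorname{PSL}}

\begin{document}
\title[The Jakobson-Naud conjecture in dimension three]{The Jakobson-Naud conjecture fails for hyperbolic three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

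\begin{abstract}
The Jakobson-Naud conjecture predicts that a convex co-compact hyperbolic manifold whose limit set has dimension $\delta$ has only finitely many resonances in $\re s\ge\sigma$, for each $\sigma>\delta/2$. We show that this is false in dimension three, and in every higher dimension. For each $\eps>0$ we construct Zariski dense classical Schottky groups with $\delta<1$ and infinitely many resonances in $\re s>3/5-\eps$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X=\Gamma\backslash\hh^{n+1}$ be a non-elementary convex co-compact hyperbolic manifold of infinite volume, and let $\delta\in(0,n)$ be the Hausdorff dimension of the limit set of $\Gamma$. By the work of Mazzeo-Melrose \cite{MM} and Guillop\'e-Zworski \cite{GZ}, the resolvent
\[
R_X(s):=(\Delta_X-s(n-s))^{-1}
\]
continues meromorphically from $\re s>n/2$ to $\cc$. Its poles form the set $\mc{R}_X$ of \emph{resonances}. Patterson-Perry \cite{PP} proved that away from the real axis these are exactly the zeros of the Selberg zeta function $Z_\Gamma(s)$.

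The number of resonances in a large disk can be bounded even in the presence of cusps of any rank, as shown by Borthwick-Guillarmou \cite{BG}. In vertical strips, Guillop\'e-Lin-Zworski \cite{GLZ} and Datchev-Dyatlov \cite{DD} bounded the number of resonances up to height $T$ by $\mc{O}(T^{1+\delta})$. These estimates do not say which strips actually contain infinitely many resonances. That information, which governs the decay of high frequency waves and the remainder in the prime geodesic theorem, is carried by the \emph{essential spectral gap}
\[
G(X):=\inf\bigl\{\sigma\in\rr;\ \mc{R}_X\cap\{\re s\ge\sigma\}\text{ is finite}\bigr\}.
\]
Jakobson-Naud \cite{JN} conjectured that $G(X)=\delta/2$ for surfaces. The main content of the conjecture is the inequality
\begin{equation}\label{JN.conj}
G(X)\le \delta/2,
\end{equation}
which expresses square root cancellation in sums over closed geodesics. It is stated for all dimensions in Dyatlov \cite[\S1]{Dy1}.

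Naud \cite{Na1} and Stoyanov \cite{St} proved that $G(X)<\delta$. The fractal uncertainty principle of Dyatlov-Zahl \cite{DZ} led to the bound $G(X)<1/2$ for all surfaces, due to Bourgain-Dyatlov \cite{BD}. For recent quantitative results see Soares \cite{So} in dimension two and Jin-Zhang-Zhang \cite{JZZ} in dimension three. In support of \eqref{JN.conj}, Naud \cite{Na2} for surfaces and Dyatlov \cite{Dy1} in all dimensions showed that the counting exponent $1+\delta$ can be lowered to the right of the line $\re s=\delta/2$, although the numerical evidence discussed in \cite{Dy1} does not confirm the conjecture. In the other direction, Jakobson-Naud \cite{JN} proved for surfaces that $G(X)\ge\delta/2-\delta^2$, and that $G(X)\ge\delta/2-1/4$ for subgroups of arithmetic groups with $\delta>1/2$. We know of no published example with $G(X)>\delta/2$.

\bigbreak
Our examples are built from a Schottky subgroup $\Gamma_0$ of the modular group $\PSL_2(\zz)$. The dimension $\delta_0$ of its limit set is less than $1$, and can be arbitrarily close to $1$ (Lemma~\ref{thin.lemma}).

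\begin{theorem}\label{maintheorem}
Let $\Gamma_0\subset\PSL_2(\zz)$ be a Schottky group with $\delta_0>1/2$. For every $n\ge2$ and $\eps>0$ there is a Zariski dense classical Schottky group $\Gamma\subset{\rm SO}_0(n+1,1)$ such that $X=\Gamma\backslash\hh^{n+1}$ satisfies
\[
\delta_0\le\delta\le\delta_0+\eps,\qquad G(X)\ge\frac{4\delta_0-1}{5}-\eps .
\]
In particular, in every dimension $n+1\ge3$ there are such manifolds with $\delta<1$ and $G(X)>3/5-\eps$, and \eqref{JN.conj} is false.
\end{theorem}

Any $\Gamma_0$ with $\delta_0>2/3$ gives counterexamples. In dimension three, $\Gamma$ is an explicit finite index subgroup of the Kleinian group generated by a conjugate of $\Gamma_0$ and one loxodromic element $h$, whose fixed points are real and whose rotation angle is a right angle. The construction has two real parameters, and the conclusion holds for a residual set of large values of them (Theorem~\ref{dim3.thm}). It follows that square root cancellation fails in the prime geodesic theorem for these manifolds, however many resonance terms are subtracted (Proposition~\ref{pgt.prop}). We do not exhibit a specific value of the parameters, and the theorem makes no assertion about surfaces.

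The exponent has a simple heuristic explanation. Consider closed geodesics which alternate between an excursion along an element of $\Gamma_0$ and an odd number of turns around the axis of $h$, the turns having total length $l$. Two consecutive excursions take place near orthogonal planes. For this reason their lengths add up with an error of size $e^{-2l}$, instead of the usual $e^{-l}$. At $s=\sigma+it$ the excursions therefore decouple once $e^{l}>t^{1/2}$, at the price of a factor $e^{-\sigma l}\approx t^{-\sigma/2}$. The sum over one excursion is an ordinary Dirichlet series in $2s$, because $\Gamma_0$ has integer entries, and this forces it to be as large as $t^{2\delta_0-1/2-2\sigma}$. The product of the two factors exceeds $1$ when $\sigma<(4\delta_0-1)/5$. On a surface there is no room for the right angle, and the same count gives $(4\delta_0-1)/6$, which is less than $\delta_0/2$.

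The difficulty is that these geodesics form a very small part of the length spectrum, and we have no useful estimate for the contribution of the others. We argue by contradiction. A resonance-free region for a non-meagre set of parameters gives, by Baire's theorem, bounds on $\log Z_\Gamma$ which are uniform on an open set of parameters. Fourier analysis \emph{in the parameters} then isolates the geodesics with a given number $p$ of excursions and a given number of turns. An extrapolation in the number of turns removes the remaining interaction between excursions. These steps lose a power of $t$ which is independent of $p$, and the loss becomes harmless when we take $p$-th roots.

Several ingredients have a history. Orthogonal lines are the standard obstruction to the fractal uncertainty principle in higher dimensions, see \cite{Dy2,Co}. Integrality was used to bound $G(X)$ from below in \cite{JN}. Lower bounds on resonances for residual sets of metrics were obtained, by a different method, in \cite{BCHP}. The extrapolation is a version in several variables of Richardson's classical scheme.

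In \S\ref{setup.sec} we define the groups and compute the lengths of their closed geodesics. The selection of geodesics is carried out in \S\ref{select.sec} and the extrapolation in \S\ref{extrap.sec}. In \S\ref{lower.sec} we bring in the arithmetic and prove Theorem~\ref{maintheorem}. Two technical lemmas are proved in the appendices.

\bigbreak
\section{Geometry and setup}\label{setup.sec}

A \emph{classical Schottky group} is generated by orientation preserving M\"obius transformations $g_1,\dots,g_m$ of $S^n$, with $m\ge2$, for which there are disjoint closed round balls $B_{\pm1},\dots,B_{\pm m}$ such that $g_j$ maps the exterior of $B_{-j}$ onto the interior of $B_j$. Such a group is free and convex co-compact. Its finite index subgroups are again classical Schottky groups, with the same limit set. It is Zariski dense if its limit set lies in no proper round subsphere \cite{CG}.

We write $[w]$ for a non-trivial conjugacy class, $\ell(w)$ for its translation length, and $m_w$ for the largest $m$ such that $w$ is an $m$-th power in the group. The number $\delta$ is the abscissa of convergence of the Poincar\'e series \cite{Su}, and also of $\sum_{[w]}e^{-s\ell(w)}$ \cite{Pe}. We use two facts about the Selberg zeta function of a classical Schottky group, which is given for $\re s>\delta$ by
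\begin{equation}\label{Z.def}
-\log Z_\Gamma(s)=\sum_{[w]}\frac{1}{m_w}\,\frac{e^{-s\ell(w)}}{\det(1-e^{-\ell(w)}O_w)},
\end{equation}
where $O_w\in{\rm SO}(n)$ is the holonomy. First, $Z_\Gamma$ is entire and satisfies
\begin{equation}\label{GLZ.bound}
|Z_\Gamma(s)|\le C\exp(C|s|^\delta)
\end{equation}
in each vertical strip \cite{GLZ}. Second, its non-real zeros are exactly the non-real resonances \cite{PP}.

\subsection{Notations and parameters}

The group $\Gamma_0$ is fixed throughout, with $\delta_0>1/2$. We then fix $\eps\in(0,1-\delta_0)$ and an integer $q\ge4$, and set
\begin{equation}\label{sigmaq}
\sigma_q:=\frac{4\delta_0-1}{5}-\frac{4}{5q}>0 .
\end{equation}
The groups depend on two real parameters $R$ and $D$, which are large in terms of these choices. The spectral parameter is $s=\sigma+it$. For $z\in\cc^p$ we put $|z|=\max|z_\nu|$, while for a multi-index $\bk\in\nn_0^p$ we put $|\bk|=\sum k_\nu$. Constants $C,c>0$ never depend on $t$ or on the closed geodesic under consideration.

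\subsection{The groups}

By a theorem of Button \cite{Bu}, a Fuchsian Schottky group is classical, with disks symmetric about the real axis. The following fact is well known, see for instance \cite{BK}.

\begin{lemma}\label{thin.lemma}
There are Schottky subgroups of $\PSL_2(\zz)$ with $\delta_0$ arbitrarily close to $1$.
\end{lemma}
\begin{proof}
The principal congruence subgroup of level $2$ is free of rank two, and each of its parabolic elements has non-zero image in the abelianization. Its commutator subgroup thus has no parabolic elements. A normal subgroup with amenable quotient has the same critical exponent as the whole group \cite{Ro}, so the commutator subgroup has exponent $1$. The exponent of an increasing union is the supremum of the exponents \cite{Su}, and it suffices to take a large finitely generated subgroup.
\end{proof}

Some rational point lies outside the Schottky disks of $\Gamma_0$. After conjugating in $\PSL_2(\zz)$ we can assume that this point is $\infty$. If $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma_0\setminus\{1\}$, then $\gamma(\infty)=a/c$ and $\gamma^{-1}(\infty)=-d/c$ lie in the disks. Since $ad-bc=1$, the entry $c=c(\gamma)$ satisfies
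\begin{equation}\label{c.dominates}
|c|\ge1,\qquad |a|,|b|,|d|\le C|c| .
\end{equation}
Thus $\sum_{\gamma\ne1}|c(\gamma)|^{-2s}$ is comparable to the Poincar\'e series for real $s$, and has abscissa of convergence $\delta_0$.

We let $\Gamma_0$ act on $\cc\cup\{\infty\}$ through conjugation by $g_R=\left(\begin{smallmatrix}1&R\\-1&R\end{smallmatrix}\right)$. If rows and columns are indexed by the signs $+,-$, the entries of $g_R\gamma g_R^{-1}$ are
\begin{equation}\label{entries}
\gamma^{\alpha\beta}=\frac{\beta cR}{2}\Bigl(1+\frac{\alpha a+\beta d}{cR}+\frac{\alpha\beta b}{cR^2}\Bigr),\qquad \alpha,\beta\in\{\pm1\}.
\end{equation}
By \eqref{c.dominates}, the factor in parentheses is $1+\mc{O}(1/R)$, uniformly in $\gamma\ne1$. Now define
\[
\zeta:=ie^{-D},\qquad h(z):=z/\zeta,\qquad \Gamma_\omega:=\langle g_R\Gamma_0g_R^{-1},h\rangle\subset\PSL_2(\cc),\qquad\omega=(R,D).
\]
For $R$ large, $g_R$ maps the Schottky disks of $\Gamma_0$ close to the point $1$, while $h$ pairs the disks $\{|z|\le e^{-D/2}\}$ and $\{|z|\ge e^{D/2}\}$. Hence for $R$ large and $D\ge4$, $\Gamma_\omega$ is a classical Schottky group, which we identify with $\Gamma_0*\langle h\rangle$. Its limit set contains infinite subsets of $\rr$ and of $i\rr$, so it is Zariski dense in ${\rm SO}_0(3,1)$.

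Fix a surjection $\Gamma_0\to\zz/2\zz$ and let $\Gamma_0^-$ be the complement of its kernel. Together with $\langle h\rangle\to\zz/2\zz$, it induces a surjection onto the infinite dihedral group,
\[
\varpi:\Gamma_\omega\to\langle\mathsf a,\mathsf b\mid\mathsf a^2=\mathsf b^2=1\rangle,\qquad\varpi(\Gamma_0^-)=\{\mathsf a\},\quad\varpi(h)=\mathsf b .
\]
For $r\in\nn$ we set
\[
\Gamma_\omega^{(r)}:=\varpi^{-1}\bigl(\langle(\mathsf{ab})^r\rangle\bigr).
\]
This is a normal subgroup of index $2r$. The three-dimensional examples will be $\Gamma_\omega^{(4q)}\backslash\hh^3$.

\subsection{Lengths of closed geodesics}

A conjugacy class of $\Gamma_\omega$ which meets $\Gamma_0$ or $\langle h\rangle$ will be said to have no excursions. Its length does not depend on $R$. Every other class is represented by a word with $p\ge1$ \emph{excursions},
\begin{equation}\label{word}
w=\gamma_1h^{j_1}\cdots\gamma_ph^{j_p},\qquad\gamma_\nu\in\Gamma_0\setminus\{1\},\quad j_\nu\in\zz\setminus\{0\}.
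\end{equation}
The word is unique up to cyclic permutation, so the class has exactly $p/m_w$ such representatives. We put $\alpha_\nu=\operatorname{sgn}j_\nu$, $\alpha_0=\alpha_p$, and
\[
J(w):=\sum_{\nu=1}^p|j_\nu|,\qquad\bg:=(\gamma_\nu,\alpha_\nu)_{1\le\nu\le p},\qquad\ell_\bg:=2\sum_{\nu=1}^p\log\bigl|\gamma_\nu^{\alpha_{\nu-1}\alpha_\nu}\bigr| .
\]
Note that $\ell_\bg$ depends on $R$ but not on $D$.

\begin{lemma}\label{length.lemma}
There is $R_0$, depending only on $\Gamma_0$, with the following property. For each $\bg$ there is a function $f_\bg(z,R)$, holomorphic in $(z,1/R)\in\cc^p\times\cc$ for $|z|<1/20$ and $|1/R|<1/R_0$, and real for real arguments, such that
\begin{equation}\label{f.props}
|f_\bg|\le p,\qquad f_\bg(0,R)=0,\qquad f_\bg(z,\infty)=\sum_{\nu=1}^p\log(1-z_\nu),
\end{equation}
and for $R>R_0$, $D\ge4$,
\begin{equation}\label{length.formula}
\ell(w)=J(w)D+\ell_\bg+2\re f_\bg\bigl(\zeta^{|j_1|},\dots,\zeta^{|j_p|},R\bigr).
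\end{equation}
\end{lemma}
\begin{proof}
Let $S_+$ be the identity matrix and $S_-=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. With $z_\nu=\zeta^{|j_\nu|}$ we have
\[
h^{j_\nu}=\pm\zeta^{-|j_\nu|/2}S_{\alpha_\nu}\diag(1,z_\nu)S_{\alpha_\nu}.
\]
Hence the matrix of $w$ is conjugate to $\pm\zeta^{-J(w)/2}\bigl(\prod_\nu\gamma_\nu^{\alpha_{\nu-1}\alpha_\nu}\bigr)M_1\cdots M_p$, where by \eqref{entries}
\[
M_\nu:=\frac{S_{\alpha_{\nu-1}}\,g_R\gamma_\nu g_R^{-1}\,S_{\alpha_\nu}}{\gamma_\nu^{\alpha_{\nu-1}\alpha_\nu}}\begin{pmatrix}1&0\\0&z_\nu\end{pmatrix}=\begin{pmatrix}1&-z_\nu\\1&-z_\nu\end{pmatrix}+\mc{O}(1/R).
\]
We now regard $z_\nu$ and $1/R$ as complex variables. Then $M_\nu$ is holomorphic, and real for real arguments. Conjugation by $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ turns it into
\[
\begin{pmatrix}1-z_\nu&-z_\nu\\0&0\end{pmatrix}+\mc{O}(1/R),
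\]
which is within $1/10$ of $\diag(1,0)$ if $|z_\nu|<1/20$ and $|R|>R_0$. By Lemma~\ref{product.lemma}, the dominant eigenvalue of $M_1\cdots M_p$ is $e^{f_\bg}$, with $f_\bg$ holomorphic, real for real arguments, and bounded by $p$. This eigenvalue equals $\prod(1-z_\nu)$ at $R=\infty$. It equals $1$ at $z=0$, where each $M_\nu$ is lower triangular with diagonal $(1,0)$. This gives \eqref{f.props}. Finally, $\ell(w)$ is twice the logarithm of the spectral radius of $w$.
\end{proof}

The next lemma says that the derivatives of $\ell(w)$ in the two parameters detect the integers $p$ and $J(w)$. We use $\tau:=2\log R$ as a coordinate in place of $R$.

\begin{lemma}\label{deriv.lemma}
If $R_1,D_1$ are sufficiently large, the following hold uniformly for $\omega$ in
\[
\mc{P}:=(R_1,\infty)\times(D_1,\infty).
\]
\begin{enumerate}
\item We have $\sum_{[w]}e^{-(\delta_0+\eps)\ell(w)}\le C$. In particular $\delta_0\le\delta(\Gamma_\omega)\le\delta_0+\eps<1$.
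\item If $w$ has $p\ge0$ excursions, then $|\pl_\tau\ell(w)-p|\le p/(8q+4)$, and $|\pl_\tau^m\ell(w)|\le C_m\ell(w)$ for all $m\ge1$.
\item If $1\le p\le2q$, then $|\pl_D\ell(w)-J(w)|\le1/4$, and $|\pl_D^m\ell(w)|\le C_m\ell(w)$ for all $m\ge1$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $R$ large we have $|\gamma^{\alpha\beta}|\ge|c(\gamma)|R/4$, so that \eqref{length.formula} gives
\begin{equation}\label{length.lower}
\ell(w)\ge J(w)D+2\sum_{\nu=1}^p\log\frac{|c(\gamma_\nu)|R}{11}\ge J(w)+p .
\end{equation}
With $\sigma=\delta_0+\eps$, the classes with $p\ge1$ excursions contribute to the sum in (1) at most
\[
\Bigl((R/11)^{-2\sigma}\sum_{\gamma\ne1}|c(\gamma)|^{-2\sigma}\sum_{j\ne0}e^{-\sigma|j|D}\Bigr)^p\le2^{-p}
\]
for $R$ large. The contribution of the classes with no excursions is bounded, and (1) follows.

By \eqref{entries} and \eqref{length.formula}, $\ell(w)-p\tau$ is the sum of a term independent of $R$ and of the real part of a holomorphic function of $1/R$, bounded by $Cp$ on a fixed disk. Cauchy's estimates give $|\pl_\tau^m(\ell(w)-p\tau)|\le C_mp/R$ for $m\ge1$. Together with \eqref{length.lower} this proves (2).

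For $p\le2q$, all derivatives of $f_\bg$ in $z$ are uniformly bounded on $|z|\le1/40$. Since $|\pl_D^m\zeta^{j}|=j^me^{-jD}\le C_me^{-D}$ for $j\ge1$, we get $|\pl_D^m(\ell(w)-J(w)D)|\le C_me^{-D}$ for $m\ge1$. This proves (3).
\end{proof}

We call the word \eqref{word} \emph{odd} if all $\gamma_\nu$ lie in $\Gamma_0^-$ and all $j_\nu$ are odd. The odd words with $p$ excursions are parametrized by
\[
\bg\in\mc{G}_p:=(\Gamma_0^-\times\{\pm1\})^p,\qquad\bk\in\nn_0^p,\qquad j_\nu=\alpha_\nu(2k_\nu+1).
\]
For these words $\zeta^{|j_\nu|}=ix_\nu$ is purely imaginary, with
\begin{equation}\label{x.def}
x=x(\bk,D):=e^{-D}\bigl(\theta^{k_1},\dots,\theta^{k_p}\bigr),\qquad\theta:=-e^{-2D}.
\end{equation}
Since $f_\bg$ is real for real arguments, \eqref{length.formula} becomes
\begin{equation}\label{odd.length}
\ell(w)=(2|\bk|+p)D+\ell_\bg+V_\bg(x(\bk,D)),\qquad V_\bg(x):=f_\bg(ix,R)+f_\bg(-ix,R).
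\end{equation}
The interaction $V_\bg$ is even in $x$. This is where the right angle is used.

\begin{lemma}\label{V.lemma}
After increasing $R_1$, the following hold for $\omega\in\mc{P}$, $p\le2q$ and $\bg\in\mc{G}_p$. On $|x|\le1/40$, the derivatives of $V_\bg$ of each order are uniformly bounded, and
\begin{equation}\label{V.small}
V_\bg(0)=0,\qquad|\nabla V_\bg(x)|\le C|x| .
\end{equation}
Moreover, for all $\bk\in\nn_0^p$ and $m\ge1$, with $x=x(\bk,D)$,
\begin{equation}\label{V.monotone}
-\pl_D\bigl[V_\bg(x)\bigr]\ge|x|^2,\qquad\bigl|\pl_D^m\bigl[V_\bg(x)\bigr]\bigr|\le C_m(1+|\bk|)^m|x|^2 .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{f.props} and the Schwarz lemma in $1/R$,
\[
V_\bg(x)=\sum_{\nu=1}^p\log(1+x_\nu^2)+W_\bg(x),
\]
where $W_\bg$ is even, holomorphic and $\mc{O}(1/R)$ on $|x|<1/20$, and vanishes at $0$. Hence $|\nabla W_\bg(x)|\le C|x|/R$ on $|x|\le1/40$, and the first assertions follow.

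Put $n_\nu=2k_\nu+1$ and $n_*=\min n_\nu$. On functions of $x(\bk,D)$, the derivative $\pl_D$ acts as $-\sum n_\nu x_\nu\pl_{x_\nu}$. With \eqref{V.small}, this gives the second bound in \eqref{V.monotone}. Since $ye^{-yD}$ is decreasing for $y\ge1$, we have $n_\nu|x_\nu|\le n_*|x|$ for all $\nu$. Therefore
\[
-\pl_D\bigl[V_\bg(x)\bigr]=\sum_\nu\frac{2n_\nu x_\nu^2}{1+x_\nu^2}+\sum_\nu n_\nu x_\nu\pl_{x_\nu}W_\bg\ge\Bigl(\frac32-\frac CR\Bigr)n_*|x|^2 ,
\]
which gives the first bound for $R$ large.
\end{proof}

The parameter set $\mc{P}$ is fixed from now on.

\bigbreak
\section{Selection of closed geodesics}\label{select.sec}

\subsection{Truncated Dirichlet series}

By a Dirichlet series we mean a sum $u(s)=\sum_{w}a_we^{-s\ell_w}$ with $\ell_w\ge0$ and $\sum|a_w|e^{-\ell_w}<\infty$. Fix $\phi\in C^\infty(\rr;[0,1])$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, and define the truncation
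\[
u^L(s):=\sum_wa_we^{-s\ell_w}\phi(\ell_w-L).
\]
For $\re s\ge0$ we have the trivial bound
\begin{equation}\label{trivial}
|u^L(s)|\le\sum_{\ell_w\le L+1}|a_w|\le Ce^L .
\end{equation}
Let $\sigma\in(0,1)$ and $A\ge0$. We say that $u$ \emph{has growth $A$ on the line $\sigma$} if for every $B>0$ there is $C_B$ such that
\[
|u^L(\sigma+it)|\le C_B\,t^A\qquad\text{for }t\ge2,\quad0\le L\le B\log t .
\]
The point is that $A$ does not depend on $B$. By \eqref{trivial}, only large $t$ matter. For a family of series, the growth is called \emph{uniform} if $C_B$ and $\sum|a_w|e^{-\ell_w}$ are bounded over the family.

\begin{lemma}\label{trunc.lemma}
Suppose that $u$ extends holomorphically to the quadrant $\{\re s>\sigma_0,\ \im s>K\}$, where $\sigma_0>0$, and satisfies $|u(s)|\le K\im s$ there. Then $u$ has growth $1$ on every line $\sigma\in(\sigma_0,1)$. The constants depend only on $\sigma$, $\sigma_0$, $K$ and a bound for $\sum|a_w|e^{-\ell_w}$.
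\end{lemma}
\begin{proof}
The function $\tilde\phi(z)=\int\phi(y)e^{zy}\,dy=-z^{-1}\int\phi'(y)e^{zy}\,dy$ extends meromorphically from $\re z>0$, with a single simple pole at $0$, and decays rapidly in vertical strips. We have
\[
u^L(s)=\frac1{2\pi i}\int_{\re z=2}u(s+z)\,e^{zL}\,\tilde\phi(z)\,dz .
\]
For $t>2K$, move the part $|\im z|\le t/2$ of the contour to $\re z=-(\sigma-\sigma_0)/2$. The residue and the new vertical segment contribute $\mc{O}(t)$. On the rest of the contour we have $|\im z|\ge t/2$ and $|e^{zL}|\le t^{2B}$, so its contribution is $\mc{O}(t^{-\infty})$.
\end{proof}

For a Schottky group $\Gamma$ we set
\[
u_\Gamma(s):=\sum_{[w]}\frac{e^{-s\ell(w)}}{m_w}.
\]
If this converges at $s=1$, then by \eqref{Z.def},
\begin{equation}\label{u.Z}
u_\Gamma+\log Z_\Gamma\quad\text{extends to a bounded holomorphic function on }\re s>0 .
\end{equation}
For a normal subgroup $\Gamma'\subset\Gamma$ of finite index,
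\begin{equation}\label{induction}
u_{\Gamma'}(s)=[\Gamma:\Gamma']\sum_{[w]\subset\Gamma'}\frac{e^{-s\ell(w)}}{m_w},
\end{equation}
where the classes and the numbers $m_w$ on the right are those of $\Gamma$. Indeed, suppose that $w=w_0^{m}\in\Gamma'$ with $w_0$ primitive in $\Gamma$ and of order $k$ in $\Gamma/\Gamma'$. Then $[w]$ splits into $[\Gamma:\Gamma']/k$ classes of $\Gamma'$, each of which is the $(m/k)$-th power of a primitive class.

\begin{prop}\label{baire.prop}
Consider a continuous family of marked classical Schottky groups $\Gamma_\omega$ acting on $\hh^{n+1}$, with $\omega$ in an open subset of a Euclidean space and with $\sum_{[w]}e^{-\ell(w)}$ uniformly bounded. Let $\Gamma'_\omega$ be the image of a fixed normal subgroup of finite index, and let $\sigma_0\in(0,1)$. Suppose that the set of $\omega$ with $G(\Gamma'_\omega\backslash\hh^{n+1})<\sigma_0$ is not meagre.

Then there is a non-empty open set $U$ such that, for each normal subgroup $\Gamma''_\omega$ of $\Gamma_\omega$ containing $\Gamma'_\omega$, the series $u_{\Gamma''_\omega}$ has growth $1$ on every line $\sigma\in(\sigma_0,1)$, uniformly for $\omega\in U$.
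\end{prop}
\begin{proof}
For $K\in\nn$, let $\mc{E}_K$ be the set of $\omega$ for which the finitely many series $u_{\Gamma''_\omega}$ all satisfy the hypothesis of Lemma~\ref{trunc.lemma}. For $\re s>1$ these series depend continuously on $\omega$. Hence $\mc{E}_K$ is closed, by Vitali's theorem.

Suppose that $G(\Gamma'_\omega\backslash\hh^{n+1})<\sigma'<\sigma_0$ with $\sigma'>0$. Pull-back by a finite covering intertwines the resolvents, so each resonance for $\Gamma''_\omega$ is a resonance for $\Gamma'_\omega$. Thus for large $t$, $Z_{\Gamma''_\omega}$ has no zeros in the disk of radius $2-\sigma'$ centered at $2+it$. Its logarithm is bounded at the center, and has real part at most $Ct$ by \eqref{GLZ.bound}, since $\delta\le1$. By the Borel-Carath\'eodory inequality the logarithm is $\mc{O}(t)$ on the concentric disk of radius $2-\sigma_0$. In view of \eqref{u.Z}, $\omega\in\mc{E}_K$ for some $K$.

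It follows that some $\mc{E}_K$ has non-empty interior, and Lemma~\ref{trunc.lemma} applies there.
\end{proof}

\subsection{Filtering by a deformation}

When the lengths depend on a parameter $\tau$, the term $e^{-s\ell_w(\tau)}$ oscillates in $\tau$ with frequency $t\ell_w'(\tau)$. A bound which is uniform in $\tau$ therefore passes to any part of the series whose frequencies are separated from the others. The precise statement, proved in Appendix~\ref{filter.app}, is as follows.

\begin{lemma}\label{filter.lemma}
Let $u_\tau(s)=\sum_{w\in\mc{W}}a_we^{-s\ell_w(\tau)}$ have growth $A$ on the line $\sigma$, uniformly for $\tau$ in an open interval $I$. Assume that the $\ell_w$ are smooth, with $|\ell_w^{(m)}|\le C_m\ell_w$ for all $m\ge1$. Let $\tau_0\in I$, $k\in\rr$ and $\mc{W}_1\subset\mc{W}$ satisfy
\[
|\ell'_w(\tau_0)-k|\le\tfrac14\quad\text{for }w\in\mc{W}_1,\qquad|\ell'_w(\tau_0)-k|\ge\tfrac12\quad\text{for }w\notin\mc{W}_1 .
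\]
Then $\sum_{w\in\mc{W}_1}a_we^{-s\ell_w(\tau_0)}$ has growth $A$ on the line $\sigma$. The constants depend only on those in the hypotheses and on a lower bound for the distance from $\tau_0$ to $\pl I$. In particular they do not depend on $k$.
\end{lemma}

We return to the groups of \S\ref{setup.sec}. For $\sigma_0\in(0,1)$ we consider the hypothesis
\begin{equation}\label{H}\tag{H}
\parbox{0.82\textwidth}{there is a non-empty open set $U\subset\mc{P}$ such that, for each divisor $r$ of $4q$, the series $u_{\Gamma^{(r)}_\omega}$ has growth $1$ on every line $\sigma\in(\sigma_0,1)$, uniformly for $\omega\in U$.}
\end{equation}
Our goal is to show that \eqref{H} implies $\sigma_0\ge\sigma_q$.

\begin{prop}\label{select.prop}
Assume \eqref{H}, and let $p\in\{1,2,q,2q\}$. For $N\in\nn_0$ let
\[
u_{p,N}(s):=\sum_{\bg\in\mc{G}_p}\ \sum_{|\bk|=N}e^{-s\ell(w)},
\]
where $w$ is the odd word corresponding to $(\bg,\bk)$. Then $u_{p,N}$ has growth $1$ on every line $\sigma\in(\sigma_0,1)$, uniformly for $N\in\nn_0$ and $\omega$ in compact subsets of $U$.
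\end{prop}
\begin{proof}
Both $p$ and $2p$ divide $4q$. By \eqref{induction}, the series
\[
\frac1{2p}u_{\Gamma_\omega^{(p)}}(s)-\frac1{4p}u_{\Gamma_\omega^{(2p)}}(s)=\sum_{[w]\subset\Gamma_\omega^{(p)}\setminus\Gamma_\omega^{(2p)}}\frac{e^{-s\ell(w)}}{m_w}
\]
has growth $1$ uniformly on $U$. By Lemma~\ref{deriv.lemma}(2), $|\pl_\tau\ell(w)-p|$ is at most $1/4$ if $w$ has $p$ excursions, and at least $3/4$ otherwise. Lemma~\ref{filter.lemma} thus allows us to keep only the classes with $p$ excursions.

For such a class, $\varpi(w)$ is a product of at most $2p$ letters $\mathsf a,\mathsf b$, and of fewer than $2p$ unless $w$ is odd. On the other hand, $w\in\Gamma_\omega^{(p)}\setminus\Gamma_\omega^{(2p)}$ means that $\varpi(w)$ is an odd power of $(\mathsf{ab})^p$, which has word length at least $2p$. An odd word has $\varpi(w)=(\mathsf{ab})^p$. Hence the remaining classes are exactly those of the odd words. Each has $p/m_w$ representatives, so the remaining series is $p^{-1}\sum_Nu_{p,N}$.

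We now apply Lemma~\ref{filter.lemma} to this series, with the parameter $D$ and with $k=2N+p$. By Lemma~\ref{deriv.lemma}(3), this selects the words with $J(w)=2N+p$, that is, with $|\bk|=N$.
\end{proof}

\bigbreak
\section{Extrapolation in the number of turns}\label{extrap.sec}

The sums over a single excursion form the $2\times2$ matrix
\[
\mathbf F(s):=\Bigl(\sum_{\gamma\in\Gamma_0^-}|\gamma^{\alpha\beta}|^{-2s}\Bigr)_{\alpha,\beta=\pm1},
\]
which depends on $R$ but not on $D$. The traces of its powers are the Dirichlet series
\[
F_p(s):=\tr\mathbf F(s)^p=\sum_{\bg\in\mc{G}_p}e^{-s\ell_\bg}.
\]
By \eqref{odd.length}, $F_p$ is obtained from the sum over odd words with given $\bk$ by removing the factor $e^{-s(2|\bk|+p)D}$ and letting all $k_\nu\to\infty$. We will show that this limit can be computed, up to a negligible error, from the words with $e^{2|\bk|D}$ not much larger than $t^{p/2}$.

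\begin{prop}\label{extrap.prop}
Assume \eqref{H}. Let $(R,D_*)\in U$ and $p\in\{1,2,q,2q\}$. Then for this value of $R$, the series $F_p$ has growth $2+p\sigma/2$ on every line $\sigma\in(\sigma_0,1)$.
\end{prop}
\begin{proof}
Choose $\eta\in(0,1/10)$ so small that $I:=[D_*,(1+\eta)D_*]$ satisfies $\{R\}\times I\subset U$, and
\begin{equation}\label{eta.choice}
p(1+\eta)(1+3\eta)\le p+2 .
\end{equation}
Fix $\sigma$ and $B$. Let $s=\sigma+it$ with $t$ large, and let $0\le L\le B\log t$. Constants below may depend on $\sigma,B,R,I$ and on the integer $M$ introduced in Step 1, but not on $t$, $L$, $\bk$ or $D\in I$. We put
\[
k_0:=\frac{\log t}{4D_*},\qquad N_0:=p(1+3\eta)k_0 ,
\]
so that for $D\in I$ and $k\ge0$,
\begin{equation}\label{theta.size}
t^{-(1+\eta)k/(2k_0)}\le|\theta|^k\le t^{-k/(2k_0)} .
\end{equation}

For $x\in\rr^p$ with $|x|\le1/40$, define
\begin{equation}\label{Phi.def}
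\Phi(x):=\sum_{\bg\in\mc{G}_p}e^{-s(\ell_\bg+V_\bg(x))}\,\phi\bigl(\ell_\bg+V_\bg(x)-L\bigr).
\end{equation}
This function does not depend on $D$, and $\Phi(0)=F_p^L(s)$ is the quantity to be estimated. Since $|V_\bg|\le2p$, only $\mc{O}(t^B)$ values of $\bg$ contribute. By Lemma~\ref{V.lemma}, the first derivatives of $sV_\bg$ are $\mc{O}(t|x|)$, and those of order $m\ge2$ are $\mc{O}(t)=\mc{O}(t^{m/2})$. Therefore
\begin{equation}\label{Phi.deriv}
|\pl_{x_\nu}^m\Phi(x)|\le C_mt^B\bigl(t^{1/2}+t|x|\bigr)^m .
\end{equation}
Set $\Phi_\bk:=\Phi(x(\bk,D))$ for $\bk\in\nn_0^p$, and $\Phi_\bk:=0$ if some $k_\nu$ is negative. By \eqref{odd.length},
\[
\sum_{|\bk|=N}\Phi_\bk=e^{s(2N+p)D}\,u_{p,N}^{L'}(s),\qquad L'=L+(2N+p)D .
\]
For $N\le N_0$ we have $L'=\mc{O}(\log t)$, and Proposition~\ref{select.prop} gives
\begin{equation}\label{input}
\Bigl|\sum_{|\bk|=N}\Phi_\bk\Bigr|\le C\,t\,e^{2\sigma ND},\qquad0\le N\le N_0,\quad D\in I .
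\end{equation}

\medbreak\emph{Step 1: the extrapolation formula.}
For a large integer $M$, to be chosen in terms of $B$ and $\eta$, consider the polynomial
\[
\Pi(y):=(1-y)\prod_{m=1}^{M-1}\frac{1-\theta^my}{1-\theta^m}=\sum_{l=0}^M\Pi_ly^l .
\]
Its coefficients are smooth functions of $D\in I$. For $\bk\in\nn_0^p$ define
\begin{equation}\label{Psi.def}
\Psi_\bk:=\sum_{\bl\in\{0,\dots,M\}^p}\Pi_{l_1}\cdots\Pi_{l_p}\,\Phi_{\bk-\bl}.
\end{equation}
Write $k_+=\max k_\nu$ and $k_-=\min k_\nu$. We claim that if $k_+\ge M$, then
\begin{equation}\label{Psi.bound}
|\Psi_\bk|\le Ct^B\bigl(t^{1/2}|\theta|^{k_+}+t|\theta|^{k_++k_-}\bigr)^M .
\end{equation}
To see this, take $\nu$ with $k_\nu=k_+$ and fix all components of $\bl$ except $l_\nu$. Expand $\Phi$ by Taylor's formula in $x_\nu$ at $x_\nu=0$. The terms of degree $m<M$ contribute nothing to the sum over $l_\nu$, because
\[
\sum_{l=0}^M\Pi_l\,\theta^{m(k_+-l)}=\theta^{mk_+}\,\Pi(\theta^{-m})=0 .
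\]
All points involved in the remainder satisfy $|x_\nu|\le C|\theta|^{k_+}$ and $|x|\le C|\theta|^{k_-}$. Thus \eqref{Psi.bound} follows from \eqref{Phi.deriv}.

In particular $\sum_\bk\Psi_\bk$ converges absolutely. Let $\tilde\Pi_l$ be the coefficients of $\Pi(y)/(1-y)$, whose sum is $1$. The sum of $\Psi_\bk$ over the cube $\{0,\dots,K\}^p$ telescopes to
\[
\sum_\bl\tilde\Pi_{l_1}\cdots\tilde\Pi_{l_p}\,\Phi_{(K-l_1,\dots,K-l_p)} .
\]
Letting $K\to\infty$, we obtain $\Phi(0)=\sum_\bk\Psi_\bk$ for every $D\in I$. We average this against a fixed function $\chi\in C_0^\infty(\rr)$, supported in $I$ and of integral $1$:
\begin{equation}\label{extrap.formula}
F_p^L(s)=\sum_{\bk\in\nn_0^p}\int\chi(D)\,\Psi_\bk\,dD .
\end{equation}

\medbreak\emph{Step 2: the terms with $|\bk|\le N_0$.}
By \eqref{Psi.def}, the sum of $\Psi_\bk$ over $|\bk|=N$ is a linear combination, with bounded coefficients, of the sums of $\Phi_\bk$ over $|\bk|=N'$ for $N-pM\le N'\le N$. Hence \eqref{input} and \eqref{eta.choice} give
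\begin{equation}\label{main.terms}
\Bigl|\sum_{|\bk|\le N_0}\Psi_\bk\Bigr|\le Ct\,e^{2\sigma N_0D}\le Ct^{1+p\sigma(1+\eta)(1+3\eta)/2}\le Ct^{2+p\sigma/2}.
\end{equation}

\medbreak\emph{Step 3: the terms with $|\bk|>N_0$.}
For these, $k_+>(1+3\eta)k_0$, so \eqref{Psi.bound} applies when $t$ is large. We show that their total contribution to \eqref{extrap.formula} is $\mc{O}(1)$, by dividing them into three cases.

\smallbreak\emph{Case I}: $k_+\ge3k_0$. By \eqref{theta.size} we have $|\theta|^{k_+}\le t^{-3/2}$, hence $t|\theta|^{k_+}\le t^{-1/4}|\theta|^{k_+/6}$. By \eqref{Psi.bound}, the sum of $|\Psi_\bk|$ over these $\bk$ is at most
\[
Ct^{B-M/4}\sum_{\bk}|\theta|^{Mk_+/6}\le Ct^{B-M/4}.
\]

\smallbreak\emph{Case II}: $k_+<3k_0$ and $k_-\ge(1-2\eta)k_0$. Now \eqref{theta.size} gives
\[
t^{1/2}|\theta|^{k_+}\le t^{-3\eta/2},\qquad t|\theta|^{k_++k_-}\le t^{-\eta/2}.
\]
There are $\mc{O}((\log t)^p)$ such $\bk$, so their contribution is $\mc{O}((\log t)^pt^{B-M\eta/2})$. We fix $M\ge2(B+1)/\eta$, which disposes of Cases I and II.

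\smallbreak\emph{Case III}: $k_+<3k_0$ and $k_-<(1-2\eta)k_0$. Here we use the average over $D$. By \eqref{Phi.def} and \eqref{Psi.def}, the contribution is a sum of $\mc{O}(t^B(\log t)^p)$ integrals of the form
\[
e^{-it\ell_\bg}\int b(D)\,e^{-itv(D)}\,dD,\qquad v(D)=V_\bg(x),\quad x=x(\bk-\bl,D),
\]
with $\bk-\bl\in\nn_0^p$. The amplitude is
\[
b=\chi\,\Pi_{l_1}\cdots\Pi_{l_p}\,e^{-\sigma(\ell_\bg+v)}\phi(\ell_\bg+v-L).
\]
By \eqref{V.monotone} we have
\[
|v'|\ge|x|^2,\qquad|v^{(m)}|\le C_m(\log t)^m|x|^2,\qquad|b^{(m)}|\le C_m(\log t)^m ,
\]
and by \eqref{theta.size},
\[
|x|^2\ge c|\theta|^{2k_-}\ge c\,t^{-(1+\eta)(1-2\eta)}\ge c\,t^{-1+\eta}.
\]
Each integration by parts, which replaces $b$ by $\pl_D(b/(itv'))$, therefore gains a factor $\mc{O}(t^{-\eta}(\log t)^2)$. The integrals are $\mc{O}(t^{-\infty})$, uniformly in $\bg$, $\bk$ and $\bl$.

\smallbreak
Together with \eqref{extrap.formula} and \eqref{main.terms}, the three cases give $|F_p^L(s)|\le Ct^{2+p\sigma/2}$.
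\end{proof}

\bigbreak
\section{Lower bound for the essential spectral gap}\label{lower.sec}

\subsection{Power sum estimates}

We first remove most of the loss $t^2$ in Proposition~\ref{extrap.prop} by taking $q$-th roots. Some care is needed because truncation does not commute with products.

\begin{lemma}\label{root.lemma}
Assume \eqref{H}, and let $(R,D_*)\in U$ and $\sigma\in(\sigma_0,1)$. There are $B\ge3$ and $C$ such that, for $T$ large and $L=B\log T$,
\[
|F_1^L(\sigma+it)|\le CT^{\sigma/2+2/q},\qquad T\le t\le20T .
\]
\end{lemma}
\begin{proof}
Let $P_p$ be the polynomial, of degree at most $p$, with
\[
P_p(\lambda_1+\lambda_2,\lambda_1^2+\lambda_2^2)=\lambda_1^p+\lambda_2^p .
\]
Since $\mathbf F$ is a $2\times2$ matrix, $F_p=P_p(F_1,F_2)$ as Dirichlet series. For $p\in\{q,2q\}$ consider the finite sum of exponentials
\[
E:=F_p^L-P_p(F_1^L,F_2^L).
\]
All exponents $\ell_\bg$ are non-negative, and truncation changes only the terms with exponent at least $L$. Hence $E$ involves only exponents at least $L$, and $e^{Ls}E(s)$ is bounded in $\re s\ge0$.

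Fix $\sigma_1\in(\sigma_0,\sigma)$. By Proposition~\ref{extrap.prop}, $|E(\sigma_1+it)|\le C_BT^{A}$ for $T/2\le t\le40T$, where $A$ depends only on $q$. By \eqref{trivial}, $|E|\le CT^{pB}$ on the whole line $\re s=\sigma_1$. We bound the subharmonic function $\log|e^{L(s-\sigma_1)}E(s)|$ in $\re s>\sigma_1$ by its Poisson integral. Seen from $s=\sigma+it$ with $T\le t\le20T$, the complement of $\sigma_1+i[T/2,40T]$ in the boundary has harmonic measure $\mc{O}(1/T)$. At such points we obtain
\[
\log|E(s)|\le\bigl(A-B(\sigma-\sigma_1)\bigr)\log T+C_B .
\]
We fix $B\ge3$ with $B(\sigma-\sigma_1)\ge A$, so that $E(s)=\mc{O}(1)$.

At each of these points, define $\lambda_1,\lambda_2\in\cc$ by $\lambda_1+\lambda_2=F_1^L(s)$ and $\lambda_1^2+\lambda_2^2=F_2^L(s)$. Proposition~\ref{extrap.prop} now gives
\[
y_1:=\lambda_1^q+\lambda_2^q=\mc{O}(T^{2+q\sigma/2}),\qquad y_2:=\lambda_1^{2q}+\lambda_2^{2q}=\mc{O}(T^{2+q\sigma}).
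\]
The numbers $\lambda_1^q,\lambda_2^q$ are $\frac12\bigl(y_1\pm\sqrt{2y_2-y_1^2}\bigr)$. Hence $|\lambda_1|,|\lambda_2|\le CT^{\sigma/2+2/q}$.
\end{proof}

\subsection{The arithmetic estimate}

We now use the integrality of the matrices in $\Gamma_0$ to bound $F_1$ from below.

\begin{prop}\label{key.prop}
If \eqref{H} holds, then $\sigma_0\ge\sigma_q$.
\end{prop}
\begin{proof}
Since $U$ is open, it contains a point $(R,D_*)$ with $R$ rational. By \eqref{entries} there is $Q\in\nn$ such that $Q\gamma^{\alpha\beta}\in\zz$ for all $\gamma\in\Gamma_0^-$. Thus
\[
F_1(s)=\sum_{m\ge1}r(m)\,(m/Q)^{-2s},\qquad r(m)\ge0 .
\]
We have $|\gamma^{\alpha\alpha}|\asymp|c(\gamma)|\asymp\|\gamma\|$, and $\Gamma_0$ is the union of $\Gamma_0^-$ and one translate of it. Hence this series has abscissa of convergence $\delta_0$.

Let $\sigma\in(\sigma_0,1)$, and let $L=B\log T$ be as in Lemma~\ref{root.lemma}. Take $\chi\in C_0^\infty((1/2,4))$, non-negative and equal to $1$ on $[1,2]$, and set
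\[
H(s):=\int_0^\infty\chi(y/T)\,e^{-2\pi iy}\,y^{2s-1}\,dy=T^{2s}\int_0^\infty\chi(y)\,y^{2\sigma-1}e^{2i(t\log y-\pi Ty)}\,dy .
\]
For integers $m$ we have $e^{-2\pi im}=1$. For $T$ large, the truncation does not affect the terms with $m\le4T$, since $B\ge3$. Mellin inversion therefore gives
\begin{equation}\label{mellin}
\sum_mr(m)\chi(m/T)=\frac1\pi\int_\rr H(s)\,Q^{-2s}\,F_1^L(s)\,dt,\qquad s=\sigma+it .
\end{equation}
For $t\notin[T,20T]$, the derivative of the phase in $H$ has size at least $c(T+|t|)$ on the support of $\chi$, so $H(s)=\mc{O}((T+|t|)^{-\infty})$. By \eqref{trivial}, these $t$ contribute $\mc{O}(1)$ to \eqref{mellin}. For $t\in[T,20T]$, the second derivative of the phase has size $T$, and van der Corput's lemma gives $|H(s)|\le CT^{2\sigma-1/2}$. Using Lemma~\ref{root.lemma}, we conclude that
\[
\sum_{T\le m\le2T}r(m)\le C\,T\cdot T^{2\sigma-1/2}\cdot T^{\sigma/2+2/q}
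\]
for all large $T$. Summing over dyadic $T$ bounds the abscissa of convergence:
\[
2\delta_0\le\frac{5\sigma}2+\frac12+\frac2q .
\]
This says that $\sigma\ge\sigma_q$, and we let $\sigma\to\sigma_0$.
\end{proof}

\subsection{Proof of Theorem \ref{maintheorem}}

In dimension three we have the following more precise statement.

\begin{theorem}\label{dim3.thm}
For all $\omega\in\mc{P}$, the group $\Gamma_\omega^{(4q)}$ is a Zariski dense classical Schottky group with $\delta_0\le\delta\le\delta_0+\eps$. For a residual set of $\omega\in\mc{P}$,
\[
G\bigl(\Gamma_\omega^{(4q)}\backslash\hh^3\bigr)\ge\frac{4\delta_0-1}5-\frac4{5q}.
\]
\end{theorem}
\begin{proof}
The first assertion was proved for $\Gamma_\omega$ in \S\ref{setup.sec}, and it passes to subgroups of finite index. Let $0<\sigma_0<\sigma_q$. If the set where $G<\sigma_0$ were not meagre, Proposition~\ref{baire.prop} would give \eqref{H}, contrary to Proposition~\ref{key.prop}. Letting $\sigma_0$ increase to $\sigma_q$ along a sequence, we see that the set where $G<\sigma_q$ is meagre.
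\end{proof}

Taking $q>1/\eps$ proves Theorem~\ref{maintheorem} for $n=2$. Now let $n\ge3$. We let $\Gamma_\omega$ act on $\hh^{n+1}$ through ${\rm SO}_0(3,1)\subset{\rm SO}_0(n+1,1)$. We will add generators to restore Zariski density, and then filter them out.

Choose $\mc{P}$ as in \S\ref{setup.sec}, but with $\eps/2$ in place of $\eps$. We use the hyperboloid model, with Lorentz form $\langle\cdot,\cdot\rangle$ and base point $o=(1,0)$, so that $\|\beta\|=e^{d(o,\beta o)}$. The Poincar\'e series $\sum_{\beta\in\Gamma_\omega}\|\beta\|^{-\delta_0-\eps}$ is finite and lower semicontinuous on $\mc{P}$. By Baire's theorem it is bounded on some non-empty open set $\mc{P}_0$. After shrinking $\mc{P}_0$ and changing the base point, we can assume that $o$ lies outside the half-spaces spanned by the Schottky balls of $\Gamma_\omega$, for all $\omega\in\mc{P}_0$. Shrinking $\mc{P}_0$ further if necessary, we can also choose distinct points $\xi_{\pm1},\dots,\xi_{\pm n}\in S^n$, lying on no proper subsphere, whose distance from these balls is bounded below on $\mc{P}_0$.

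For $j=\pm1,\dots,\pm n$, let $g_j$ be the translation of length $\kappa$ along the geodesic from $\xi_{-j}$ to $\xi_j$. For $\kappa$ large,
\[
\hat\Gamma_{\omega,\kappa}:=\Gamma_\omega*\langle g_1\rangle*\dots*\langle g_n\rangle
\]
is a Zariski dense classical Schottky group. A conjugacy class which does not meet $\Gamma_\omega$ is represented by a word
\[
w=\beta_1g_{j_1}\cdots\beta_kg_{j_k},\qquad k\ge1,\quad\beta_\nu\in\Gamma_\omega,
\]
where $\beta_\nu\ne1$ whenever $j_\nu=-j_{\nu-1}$, and $j_0=j_k$.

Put $v_j=(1,\xi_j)$ and $z=e^{-\kappa/2}$. Then $g_j=e^\kappa Y_j\Lambda^2Y_j^{-1}$, where $\Lambda=\diag(1,z,\dots,z,z^2)$ and $Y_j$ is a fixed matrix. The first column of $Y_j$ is $v_j$, and the first row of $Y_j^{-1}$ is a multiple of $\langle v_{-j},\cdot\rangle$. Thus $w$ is conjugate to
\[
e^{k\kappa}\prod_{\nu=1}^k\Lambda Y_{j_{\nu-1}}^{-1}\beta_\nu Y_{j_\nu}\Lambda ,
\]
and the upper left entry $\mu_\nu$ of the $\nu$-th factor satisfies $|\mu_\nu|\asymp|\langle v_{-j_{\nu-1}},\beta_\nu v_{j_\nu}\rangle|$. We claim that $|\mu_\nu|\ge c\|\beta_\nu\|$. For $\beta_\nu=1$ this holds because the $\xi_j$ are distinct. For $\beta\ne1$ we have
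\[
|\langle v_j,\beta v_{j'}\rangle|=\cosh d(o,\beta o)\,(1-y\cdot\xi_{j'})\,(1-\xi_j\cdot\beta\xi_{j'}),
\]
where $y$ is the position of $\beta^{-1}o$ in the Klein model. Both $y$ and $\beta\xi_{j'}$ lie in convex hulls of Schottky balls, so the last two factors are bounded below, and the claim follows.

The $\nu$-th factor is therefore $\mu_\nu(\diag(1,0,\dots,0)+\mc{O}(z))$, and Lemma~\ref{product.lemma} gives
\[
\ell(w)=k\kappa+\sum_{\nu=1}^k\log|\mu_\nu|+\re f(z),
\]
with $f$ holomorphic and bounded by $k$ on a fixed disk about $0$. The $\mu_\nu$ do not depend on $\kappa$. By Cauchy's estimates, for $\omega\in\mc{P}_0$ and $\kappa>\kappa_1$ with $\kappa_1$ large,
\begin{equation}\label{kappa.deriv}
\ell(w)\ge\frac{k\kappa}2+\sum_\nu\log\|\beta_\nu\|,\qquad\pl_\kappa\ell(w)\ge\frac12,\qquad|\pl_\kappa^m\ell(w)|\le C_m\ell(w).
\end{equation}
After increasing $\kappa_1$, the first inequality and a geometric series show that $\sum_{[w]}e^{-(\delta_0+\eps)\ell(w)}$ is uniformly bounded for these groups. Hence $\delta_0\le\delta(\hat\Gamma_{\omega,\kappa})\le\delta_0+\eps$.

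Extend $\varpi$ by $\varpi(g_j)=1$, and define $\hat\Gamma_{\omega,\kappa}^{(r)}$ as before. Suppose that for some $\sigma_0\in(0,\sigma_q)$ we have $G(\hat\Gamma^{(4q)}_{\omega,\kappa}\backslash\hh^{n+1})<\sigma_0$ on a non-meagre subset of $\mc{P}_0\times(\kappa_1,\infty)$. By Proposition~\ref{baire.prop}, the series $u_{\hat\Gamma^{(r)}_{\omega,\kappa}}$ with $r$ dividing $4q$ have growth $1$, uniformly on an open set $U\times I$. Write them in the form \eqref{induction}, and apply Lemma~\ref{filter.lemma} in the parameter $\kappa$ to select the frequency $0$. By \eqref{kappa.deriv}, this retains exactly the classes which meet $\Gamma_\omega$. Since $\Gamma_\omega$ is a free factor, these correspond bijectively to the classes of $\Gamma_\omega$, with the same $m_w$. The retained series is therefore $u_{\Gamma_\omega^{(r)}}$. Thus \eqref{H} holds, which contradicts Proposition~\ref{key.prop}.

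We conclude that $G(\hat\Gamma^{(4q)}_{\omega,\kappa}\backslash\hh^{n+1})\ge\sigma_q$ for a residual set of parameters, and we take $q>1/\eps$ again. The last assertion of Theorem~\ref{maintheorem} follows from Lemma~\ref{thin.lemma}, by choosing first $\delta_0$ close to $1$ and then $\eps<1-\delta_0$. \qed

\subsection{Counting closed geodesics}

Define the weighted counting function
\[
\psi_X(y):=\sum_{[w],\ e^{\ell(w)}\le y}\frac{\ell(w)}{m_w}.
\]
The prime geodesic theorem \cite{Pe} gives $\psi_X(y)\sim y^\delta/\delta$. Square root cancellation would mean that, after subtracting finitely many powers of $y$, the remainder is $\mc{O}(y^{\delta/2+\eps})$.

\begin{prop}\label{pgt.prop}
For every $n\ge2$ and $\sigma\in(0,3/5)$ there is a Zariski dense classical Schottky group $\Gamma\subset{\rm SO}_0(n+1,1)$ with $\delta<1$ for which no expansion
\[
\psi_X(y)=\sum_{j=1}^Kc_jy^{s_j}+\mc{O}(y^\sigma),\qquad c_j,s_j\in\cc,
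\]
holds as $y\to\infty$.
\end{prop}
\begin{proof}
Take $\Gamma$ with $\delta<1$ and $G(X)>\sigma$. We have $-u_\Gamma'(s)=s\int_1^\infty\psi_X(y)y^{-s-1}\,dy$. By \eqref{u.Z}, such an expansion would imply that $Z'_\Gamma/Z_\Gamma$ has finitely many poles in $\re s>\sigma$. This would give $G(X)\le\sigma$.
\end{proof}

\bigbreak
\appendix
\section{Products of matrices close to a projection}

Let $E_1=\diag(1,0,\dots,0)$ act on $\cc^{d}$, equipped with the Hermitian norm.

\begin{lemma}\label{product.lemma}
If $\|A_\nu-E_1\|<1/10$ for $\nu=1,\dots,p$, then $A_1\cdots A_p$ has a unique eigenvalue of maximal modulus. It has the form $e^f$, where $f$ is a holomorphic function of the entries of the $A_\nu$, real for real entries, and $|f|\le p$.
\end{lemma}
\begin{proof}
For $\xi$ in the unit ball of $\cc^{d-1}$, write $A_\nu(1,\xi)=\lambda_\nu(\xi)\,(1,T_\nu\xi)$. Since $\sqrt2/10<1/7$, we have $|\lambda_\nu(\xi)-1|\le1/7$ and $\|T_\nu\xi\|\le1/6$. By Cauchy's estimate, the differential of $T_\nu$ has norm at most $1/5$ on the closed ball of radius $1/6$. Hence $T_1\circ\dots\circ T_p$ has a unique fixed point $\xi_*$ in this ball. It is the uniform limit of the iterates of $0$, so it is holomorphic in the entries, and real when they are real.

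The vector $(1,\xi_*)$ is an eigenvector of $A_1\cdots A_p$ with eigenvalue $e^f$, where
\[
f=\sum_{\nu=1}^p\log\lambda_\nu(T_{\nu+1}\cdots T_p\,\xi_*),\qquad|f|\le p\log(7/6).
\]
The ratios of the other eigenvalues to $e^f$ are the eigenvalues of the differential of $T_1\circ\dots\circ T_p$ at $\xi_*$. They have modulus at most $5^{-p}$.
\end{proof}

\section{Proof of the filtering lemma}\label{filter.app}

We prove Lemma~\ref{filter.lemma}. Choose a Schwartz function $\Theta$ whose Fourier transform $\hat\Theta(\xi)=\int\Theta(v)e^{-iv\xi}\,dv$ is equal to $1$ near $[-1/4,1/4]$ and has compact support in $(-1/2,1/2)$. Fix $B$. Let $s=\sigma+it$ with $t$ large, and let $0\le L\le B\log t$. For $|v|\le t^{1/4}$ the point $\tau_0+v/t$ lies in $I$, and the hypothesis gives
\begin{equation}\label{filter.int}
\int_{|v|\le t^{1/4}}\Theta(v)\,e^{ikv}\,u^L_{\tau_0+v/t}(s)\,dv=\mc{O}(t^A).
\end{equation}
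The contribution of $w$ to this integral is
\[
a_we^{-it\ell_w(\tau_0)}\int_{|v|\le t^{1/4}}\Theta(v)\,e^{-i\xi_wv}\,b_w(v)\,dv,\qquad\xi_w:=\ell_w'(\tau_0)-k .
\]
Here, with $\ell=\ell_w(\tau_0+v/t)$,
\[
b_w(v):=e^{-\sigma\ell}\,\phi(\ell-L)\,e^{-i\vartheta_w(v)},\qquad\vartheta_w(v):=t\bigl(\ell-\ell_w(\tau_0)\bigr)-v\,\ell_w'(\tau_0).
\]

We need only consider those $w$ for which $b_w$ does not vanish identically on $|v|\le t^{1/4}$. Since $|\ell_w'|\le C_1\ell_w$, they satisfy $\ell\le2(L+1)$ throughout this range, once $t$ is large. The sum of $|a_w|$ over them is therefore $\mc{O}(t^{2B})$. For these $w$, all derivatives of $\ell_w$ are $\mc{O}(\log t)$, so that
\[
\vartheta_w'=\mc{O}(t^{-3/4}\log t),\qquad\vartheta_w^{(m)}=\mc{O}(t^{1-m}\log t)\quad\text{for }m\ge2 .
\]
It follows that $b_w^{(m)}=\mc{O}(t^{-m/3})$ for every $m\ge0$.

Replace $b_w$ by its Taylor polynomial of degree $M-1$ at $0$, and then extend the integral to $\rr$. The total error is $\mc{O}(t^{-M/3})$, uniformly in $w$ and $k$. We have
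\[
\int\Theta(v)\,e^{-i\xi_wv}\,v^m\,dv=i^m\hat\Theta^{(m)}(\xi_w).
\]
By the assumption on $\xi_w$, this equals $1$ if $m=0$ and $w\in\mc{W}_1$, and vanishes in all other cases. Thus the left side of \eqref{filter.int} equals
\[
\sum_{w\in\mc{W}_1}a_we^{-s\ell_w(\tau_0)}\phi\bigl(\ell_w(\tau_0)-L\bigr)+\mc{O}(t^{2B-M/3}).
\]
Taking $M\ge6B$ proves the lemma. \qed

\end{document}
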